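\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Number of nodal domains]{Number of nodal domains of Neumann eigenfunctions on surfaces with a convex boundary arc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has long been asked whether every membrane has eigenfunctions with arbitrarily many nodal domains. We answer this for smooth plane domains with the Neumann boundary condition, and obtain a power of the eigenvalue. Every orthonormal eigenbasis contains infinitely many $\phi_j$ with at least $\lambda_j^{2/3+\delta}$ nodal domains, where $\lambda_j^2$ is the eigenvalue and $\delta>0$ is absolute. The same holds on any compact surface whose boundary contains a smooth strictly convex arc. No ergodicity, symmetry or genericity is assumed. Whispering gallery waves account for the exponent $2/3$. The gain beyond it comes from the scarcity of additive relations among the zeros of $\Ai'$.
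\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,g)$ be a compact connected Riemannian surface with non-empty Lipschitz boundary. We study the Neumann problem
\[
\begin{cases}
-\Delta\phi_j=\lambda_j^2\phi_j & \text{in }\Omega,\\
\partial_\nu\phi_j=0 & \text{on }\partial\Omega .
\end{cases}
\]
Throughout, $\{\phi_j\}$ is an arbitrary real orthonormal basis of eigenfunctions, with $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$. The nodal domains of $\phi_j$ are the components of $\{\phi_j\neq0\}$ in the interior of $\Omega$, and $N(\phi_j)$ is their number.

Courant's theorem bounds $N(\phi_j)$ above by $j+1$. The examples of Stern and Lewy show that $N(\phi_j)$ can stay bounded along a subsequence. Whether $\limsup N(\phi_j)=\infty$ in general is listed as an open problem in \cite[\S6]{BHH} and \cite{Z2}. Jung and Zelditch \cite{JZ} proved it for non-positively curved surfaces with concave boundary, using the ergodicity of the billiard flow. They also asked for a quantitative lower bound on the number of nodal points on the boundary.

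We begin with plane domains. Put $\delta=1/12000$.

\begin{theorem}\label{plane}
Let $\Omega\subset\R^2$ be any bounded domain with smooth boundary. Then infinitely many members of every orthonormal basis of Neumann eigenfunctions satisfy
\[
N(\phi_j)\ge\lambda_j^{2/3+\delta}.
\]
In particular, $\limsup_{j\to\infty}N(\phi_j)/j^{1/3}=\infty$.
\end{theorem}

The proof uses only a small piece of the boundary. By a \emph{convex arc} we mean an open arc $\Gamma\subset\partial\Omega$ along which the boundary is smooth and has positive geodesic curvature. The sign is chosen so that the boundary of a Euclidean disc qualifies.

\begin{theorem}\label{general}
Suppose that $\partial\Omega$ contains a convex arc. For every sufficiently large $\lambda$ there is a $j$ with
\[
|\lambda_j-\lambda|\le\lambda^{1/3}\qquad\text{and}\qquad N(\phi_j)\ge\lambda_j^{2/3+\delta}.
\]
\end{theorem}

The boundary of a smooth bounded plane domain has positive curvature near a point farthest from the origin. So Theorem \ref{plane} follows from Theorem \ref{general} and Weyl's law. Theorem \ref{general} also covers the Bunimovich stadium and, by Gauss--Bonnet, every non-positively curved disc with smooth boundary.

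\subsection{Outline of the proof of Theorem \ref{general}}

Write $f_j=\phi_j|_\Gamma$. Let $K_\Gamma(\phi_j)$ be the number of sign changes of $f_j$. This is the supremum of the $K$ for which $f_j$ takes non-zero values of alternating signs at $K+1$ successive points of $\Gamma$. The analytic result behind Theorem \ref{general} is the following, in which $\delta_0=1/11403>\delta$.

\begin{theorem}\label{boundary}
Let $\Gamma$ be a convex arc. There is $c>0$ such that, for all large $\lambda$,
\[
\max_{|\lambda_j-\lambda|\le\lambda^{1/3}}K_\Gamma(\phi_j)\ \ge\ c\,\frac{\lambda^{2/3+\delta_0}}{(\log\lambda)^2}.
\]
\end{theorem}

As in \cite{GRS,JZ}, Euler's inequality then turns sign changes into nodal domains (Lemma \ref{euler}).

\subsection{Outline of the proof of Theorem \ref{boundary}}

Fix a non-zero cutoff $\chi\ge0$ in $C_c^\infty(\Gamma)$, supported in a short subarc. We average over the spectrum near $\lambda$ with the weights
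\[
w_j=w_j(\lambda)=\bigl(1+\lambda^{-2}(\lambda_j^2-\lambda^2)^2\bigr)^{-1},
\]
and estimate the $L^1$ norms of the boundary values from both sides.

\begin{proposition}\label{upper}
For all large $\lambda$ and all $K\ge0$,
\[
\sum_{j:\,K_\Gamma(\phi_j)\le K}w_j\,\|\chi f_j\|_{L^1}^2\ \le\ C(K+1)(\log\lambda)^2 .
\]
\end{proposition}

\begin{proposition}\label{lower}
For all large $\lambda$,
\[
\sum_jw_j\,\|\chi f_j\|_{L^1}^2\ \ge\ c\,\lambda^{2/3+\delta_0}.
\]
\end{proposition}

Proposition \ref{upper} holds because a function with few sign changes has its $L^1$ norm controlled by its low Fourier modes. Those modes obey a bound of Kuznecov type.

Proposition \ref{lower} is where convexity enters. A normalized whispering gallery wave has size $\lambda^{1/3}$ along $\Gamma$. One such wave already gives the lower bound $c\lambda^{2/3}$. Testing the $f_j$ against one fixed bounded function can do no better, by Tataru's trace estimate \cite{T}.

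To go further we use $M$ waves, whose total boundary mass is of order $\lambda^{2/3}M^{1/3}$. In an eigenfunction these waves might interfere and form narrow peaks of small $L^1$ norm. Their frequencies, however, are given by the zeros of $\Ai'$. We prove that a real number is very close to a sum of two of these $M$ zeros in only $O(M^{2/7})$ ways. Since $2/7<1/3$, interference cannot cancel the gain.

\subsection{Related and future work}

The comparison of $\int|f|$ with period integrals, followed by an Euler characteristic argument, comes from Ghosh--Reznikov--Sarnak \cite{GRS} and Jung--Zelditch \cite{JZ}. Jang and Jung \cite{JJ} replaced sup norm estimates by Bochner's theorem, and Hezari \cite{He} treated ergodic billiards with piecewise smooth boundary. These qualitative results rest on quantum ergodicity.

Zelditch \cite{Z1} obtained a logarithmic rate on negatively curved surfaces with a reflection. Power lower bounds are known for Hecke--Maass forms on the modular surface: conditionally in \cite{GRS}, and unconditionally with exponent $1/6-\varepsilon$ in recent work of Zenz \cite{Ze}, who also surveys that subject. We know of no published power bound for general smooth plane domains.

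Several of our tools are classical. The Airy ansatz for whispering gallery waves is in \cite{BB}. The use of representation counts to compare $L^1$, $L^2$ and $L^4$ norms is the $\Lambda(4)$ method of Zygmund and Rudin \cite{R}. The count in the appendix uses the determinant method of Bombieri and Pila \cite{BP}, which Huxley \cite{Hu} extended to points close to a curve.

Our theorems do not settle the general problem. They say nothing about closed surfaces, the Dirichlet condition, or boundaries that are everywhere concave. Unlike \cite{JZ}, they give a subsequence that need not have density one. Nor do we expect the exponent to be sharp. For piecewise analytic plane domains the number of boundary nodal points is $O(\lambda)$ \cite{TZ}, and order $\lambda$ is the predicted size in chaotic billiards \cite{BGS}. We have not optimized $\delta$. A stronger form of Lemma \ref{count} would improve it.

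\section{Boundary values of quasimodes}

\subsection{Coordinates}

Shortening $\Gamma$ can only decrease $K_\Gamma$. We may therefore assume that $\Gamma$ is parametrized by arc length $s\in I$, with $|I|\le1$, and has a collar $I\times[0,y_0)$ on which
\[
g=dy^2+J(s,y)^2ds^2,\qquad J=1-\kappa(s)y+O(y^2),\qquad \kappa\ge\kappa_0>0 .
\]
All coefficients are smooth up to the closure of the collar. Put
\begin{equation}\label{bsigma}
b(s)=(2\kappa(s))^{1/3},\qquad \sigma(s)=\frac12\int^s b^2 .
\end{equation}
We may also assume $|\sigma(I)|\le1$. A function supported in $I$ can then be regarded as a function on $\R/2\pi\Z$, in either of the variables $s$ and $\sigma$.

Fix $\psi\in C_c^\infty([0,y_0))$ equal to $1$ near $0$. By elliptic regularity, the eigenfunctions are smooth up to $\Gamma$. Implied constants may depend on $\Omega,\Gamma,\chi,\psi$, but never on $\lambda$, $K$ or the eigenbasis.

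\subsection{The quasimode norm}

For $\lambda\ge1$ and $u$ in the domain of the Neumann Laplacian, set
\[
\|u\|_\lambda^2=\|u\|_{L^2}^2+\lambda^{-2}\|(\Delta+\lambda^2)u\|_{L^2}^2=\sum_jw_j^{-1}|\langle u,\phi_j\rangle|^2 .
\]
We use this norm through two consequences of Cauchy--Schwarz, for a linear functional $L$.
\begin{enumerate}
\item[(D1)] If $|Lu|\le B\|u\|_\lambda$ for all finite linear combinations $u$ of eigenfunctions, then $\sum_jw_j|L\phi_j|^2\le B^2$.
\item[(D2)] If $L$ is continuous on $H^1(\Omega)$, then $|Lv|^2\le\|v\|_\lambda^2\sum_jw_j|L\phi_j|^2$ for every $v$ in the domain of the Neumann Laplacian.
\end{enumerate}
Integration by parts gives $\|\nabla u\|_{L^2}\lesssim\lambda\|u\|_\lambda$. The function $U=\chi(s)\psi(y)u$ again satisfies the Neumann condition, and hence
\begin{equation}\label{cut}
\|U\|_\lambda\lesssim\|u\|_\lambda,\qquad\|\nabla U\|_{L^2}\lesssim\lambda\|u\|_\lambda .
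\end{equation}

\subsection{Local Weyl bound}

We quote the case $q=\infty$ of the spectral cluster estimates of Smith and Sogge \cite{SS}; see also Grieser \cite{G}. On a compact surface with smooth boundary, the Neumann eigenfunctions satisfy
\begin{equation}\label{SS}
\sum_{\mu\le\lambda_j\le\mu+1}|\phi_j(x)|^2\le C(1+\mu)
\end{equation}
uniformly in $\mu\ge0$ and in $x$, up to and including the boundary.

\begin{lemma}\label{weyl}
Uniformly in $s$ and $\lambda\ge1$,
\[
\sum_jw_j|\chi f_j(s)|^2\lesssim\lambda,\qquad
\sum_{|\lambda_j-\lambda|>\lambda^{1/3}}w_j|\chi f_j(s)|^2\lesssim\lambda^{2/3}.
\]
\end{lemma}

\begin{proof}
We have $w_j\lesssim(1+|\lambda_j-\lambda|)^{-2}$ for $\lambda_j\le2\lambda$, and $w_j\lesssim\lambda^2\lambda_j^{-4}$ for $\lambda_j>2\lambda$. Thus a bound of the form \eqref{SS} at a point gives both assertions at that point, by summation over unit intervals.

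It remains to allow a boundary that is not smooth away from $\Gamma$. Embed the part of the collar containing the support of $\chi\psi$ isometrically in a compact surface with smooth boundary. Expand $U$ in the eigenfunctions of that surface. The first assertion for that surface, together with \eqref{cut}, gives $|U(s,0)|^2\lesssim\lambda\|u\|_\lambda^2$. By (D1), the first assertion holds on $\Omega$.

Applying it with $\mu$ in place of $\lambda$ gives \eqref{SS} for the functions $\chi f_j$. The second assertion follows as above.
\end{proof}

\section{A Kuznecov bound: Proof of Proposition \ref{upper}}

Kuznecov formulas for a fixed test function appear in \cite{JZ}. We need only an upper bound, but it must be uniform in the frequency of the test function.

\begin{lemma}\label{kuz}
For every integer $n$ with $|n|\le\lambda/2$,
\[
\sum_jw_j\Bigl|\int\chi f_j\,e^{-ins}\,ds\Bigr|^2\lesssim1 .
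\]
\end{lemma}

\begin{proof}
Let $u$ be a finite combination of eigenfunctions with $\|u\|_\lambda\le1$. Regard $U=\chi\psi u$ as a function on $(\R/2\pi\Z)\times[0,y_0]$. Choose a smooth real $q(s,y)$ that equals $J^{-2}$ on the support of $\chi\psi$ and equals $1$ on $y=0$. There $\Delta$ differs from $\partial_y^2+\partial_sq\partial_s$ by a first order operator. By \eqref{cut},
\[
U_{yy}+\partial_s(qU_s)+\lambda^2U=R_1,\qquad\|R_1\|_{L^2}\lesssim\lambda,\qquad U_y(s,0)=0 .
\]

Let $P$ be the Fourier multiplier $p(n/\lambda)$ in $s$, where $p\in C_c^\infty((-2/3,2/3))$ equals $1$ on $[-1/2,1/2]$. For fixed $y$, the kernel of $\partial_s[P,q]$ is $O(\lambda(1+\lambda|s-s'|)^{-3})$. By Schur's test this operator is bounded on $L^2$, uniformly in $\lambda$ and $y$. So $V=PU$ satisfies
\[
V_{yy}+\partial_s(qV_s)+\lambda^2V=R_2:=PR_1-\partial_s[P,q]U_s,\qquad\|R_2\|_{L^2}\lesssim\lambda .
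\]

The energy $\mathcal E(y)=\int(|V_y|^2+\lambda^2|V|^2-q|V_s|^2)\,ds$ vanishes at $y=y_0$, and
\[
\mathcal E'(y)=2\operatorname{Re}\int R_2\overline{V_y}\,ds-\int q_y|V_s|^2\,ds .
\]
Therefore $\mathcal E(0)\lesssim\lambda^2$. On the other hand $q(s,0)=1$ and $V$ has frequencies at most $2\lambda/3$, so $\mathcal E(0)\ge\frac59\lambda^2\|V(\cdot,0)\|_{L^2}^2$.

It follows that the $n$-th Fourier coefficient of $\chi u|_\Gamma$ is $O(1)$ for $|n|\le\lambda/2$. Now apply (D1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Write $F_j=\chi f_j$, and choose $L$ with $2^L\le\lambda/2<2^{L+1}$. Divide $\Z$ into the blocks
\[
B_0=\{0\},\qquad B_\nu=\{2^{\nu-1}\le|n|<2^\nu\}\quad(1\le\nu\le L),\qquad B_{L+1}=\{|n|\ge2^L\}.
\]
Using Lemma \ref{kuz} for $\nu\le L$ and Lemma \ref{weyl} for $\nu=L+1$, we get
\begin{equation}\label{blocks}
\sum_jw_j\|\widehat{F_j}\|_{\ell^2(B_\nu)}^2\lesssim2^\nu\qquad(0\le\nu\le L+1).
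\end{equation}

Suppose $K_\Gamma(\phi_j)\le K$. Then $|F_j|=hF_j$ for a function $h:\R/2\pi\Z\to\{\pm1\}$ with at most $K+2$ jumps. Such a function satisfies $\|h(\cdot+t)-h\|_{L^2}^2\lesssim(K+1)|t|$. Taking $t=1/r$ in Parseval's identity gives
\[
\sum_{r\le|n|<2r}|\widehat h(n)|^2\lesssim(K+1)/r .
\]
Hence $\|\widehat h\|_{\ell^2(B_\nu)}^2\lesssim(K+1)2^{-\nu}$ for every block. By Parseval and Cauchy--Schwarz,
\[
\|F_j\|_{L^1}^2=\Bigl(\int hF_j\Bigr)^2\lesssim(K+1)(L+2)\sum_{\nu=0}^{L+1}2^{-\nu}\|\widehat{F_j}\|_{\ell^2(B_\nu)}^2 .
\]
The function $h$ depends on $j$, but it no longer appears on the right. Multiply by $w_j$, sum, and use \eqref{blocks}.
\end{proof}

\section{Whispering gallery waves along a convex arc}

\subsection{The Airy function}

Let $-\zeta_1>-\zeta_2>\cdots$ be the zeros of $\Ai'$. We use the following facts from \cite[\S\S9.7--9.9]{DLMF}.

\begin{enumerate}
\item[(A1)] $\Ai''(z)=z\Ai(z)$. For $z\le0$ we have $|\Ai(z)|\lesssim(1+|z|)^{-1/4}$ and $|\Ai'(z)|\lesssim(1+|z|)^{1/4}$. Both functions decay faster than exponentially as $z\to+\infty$.
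\item[(A2)] With $t_k=\frac{3\pi}8(4k-3)$, there is a complete asymptotic expansion
\[
\zeta_k\sim t_k^{2/3}\bigl(1-\tfrac7{48}t_k^{-2}+\cdots\bigr)
\]
in powers of $t_k^{-2}$. Also $|\Ai(-\zeta_k)|\asymp\zeta_k^{-1/4}$.
\item[(A3)] For large $\zeta$ we have $|\Ai'(-\zeta)|\asymp\zeta^{3/4}\min_k|\zeta-\zeta_k|$, and the gap between consecutive $\zeta_k$ near $\zeta$ is $\asymp\zeta^{-1/2}$.
\end{enumerate}

For (A3), write $\Ai'(-\zeta)$ as its modulus times the sine of its phase. The modulus is $\asymp\zeta^{1/4}$, and the derivative of the phase has size $\asymp\zeta^{1/2}$.

\subsection{Construction of the waves}

We need an error estimate that is uniform in the Airy parameter. We also need it when the wave does not satisfy the Neumann condition.

\begin{lemma}\label{wave}
Let $1\le\zeta\le\lambda^{1/100}$ and $\omega=\lambda^{1/3}\zeta$. Let $a$ be a smooth function on $I$, supported in $\operatorname{supp}\chi$, with $\|a\|_{C^2}\lesssim1$. There is a smooth function $v$, supported in the collar, such that
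\begin{align}
v(s,0)&=\Ai(-\zeta)\,a(s)\,e^{i(\lambda s-\omega\sigma(s))},\label{trace}\\
v_y(s,0)&=\lambda^{2/3}\Ai'(-\zeta)\,a(s)b(s)\,e^{i(\lambda s-\omega\sigma(s))},\label{normal}
\end{align}
and
\begin{equation}\label{size}
\|v\|_{L^2}+\lambda^{-1}\|(\Delta+\lambda^2)v\|_{L^2}\lesssim\lambda^{-1/3}\zeta^{1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Put $t=\lambda^{2/3}b(s)y$ and $v=\psi(y)e^{i\Theta}W$, where
\[
\Theta=\lambda s-\omega\sigma(s)-\lambda\frac{b'(s)}{2b(s)}y^2,\qquad W=a(s)\Ai(t-\zeta).
\]
Then \eqref{trace} and \eqref{normal} are immediate. On the support of $\psi'$ we have $t\gtrsim\lambda^{2/3}$, so terms containing a derivative of $\psi$ are $O(\lambda^{-\infty})$. It remains to estimate
\begin{equation}\label{conj}
e^{-i\Theta}(\Delta+\lambda^2)(e^{i\Theta}W)=(\lambda^2-|\nabla\Theta|^2)W+\Delta W+2i\langle\nabla\Theta,\nabla W\rangle+i(\Delta\Theta)W .
\end{equation}
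Write $\rho=\zeta+t$ and $\mathcal A=|\Ai(t-\zeta)|+|\Ai'(t-\zeta)|$. Note that $y\lesssim\lambda^{-2/3}\rho$.

We have $J^{-2}=1+2\kappa y+O(y^2)$ and $\Theta_y=O(\lambda y)$. By \eqref{bsigma},
\[
\Theta_s=\lambda-\tfrac12\lambda^{1/3}\zeta b^2+O(\lambda y^2),\qquad 2\kappa y\lambda^2=\lambda^{4/3}b^2t .
\]
It follows that
\[
\lambda^2-|\nabla\Theta|^2=\lambda^2-\Theta_y^2-J^{-2}\Theta_s^2=\lambda^{4/3}b^2(\zeta-t)+O(\lambda^{2/3}\rho^2).
\]
By the Airy equation,
\[
\Delta W=W_{yy}+O(|W_y|+|W_s|+|W_{ss}|)=\lambda^{4/3}b^2(t-\zeta)W+O(\lambda^{2/3}\rho^3\mathcal A).
\]
So the terms of order $\lambda^{4/3}$ in \eqref{conj} cancel.

Next, $J^{-2}\Theta_s=\lambda+O(\lambda^{1/3}\rho)$, and
\[
W_s=a'\Ai(t-\zeta)+\frac{b'}b\,at\Ai'(t-\zeta),\qquad
\Theta_yW_y=-\lambda\frac{b'}b\,at\Ai'(t-\zeta).
\]
The terms with $t\Ai'$ cancel in $\Theta_yW_y+\lambda W_s$; this is the purpose of the quadratic term in $\Theta$. Thus
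\[
\langle\nabla\Theta,\nabla W\rangle=\lambda a'\Ai(t-\zeta)+O(\lambda^{1/3}\rho^2\mathcal A).
\]
Finally, $\Delta\Theta=O(\lambda)$. Altogether, \eqref{conj} is $O(\lambda|\Ai(t-\zeta)|+\lambda^{2/3}\rho^3\mathcal A)$.

By (A1),
\[
\int_0^\infty\Ai(t-\zeta)^2\,dt\lesssim\zeta^{1/2},\qquad\int_0^\infty\rho^6\mathcal A^2\,dt\lesssim\zeta^{15/2}.
\]
Since $dy\asymp\lambda^{-2/3}dt$ and $\zeta^7\le\lambda^{2/3}$, we obtain \eqref{size}.
\end{proof}

\subsection{The boundary spectrum near glancing}

For the rest of the proof, set
\[
M=\lfloor\lambda^{1/543}\rfloor,\qquad\omega_k=\lambda^{1/3}\zeta_k,\qquad d(\omega)=\min_k|\omega-\omega_k|,
\]
and let $n_k$ be an integer nearest to $\omega_k$. For $k\asymp M$ we have $\zeta_k\asymp M^{2/3}$, and the gaps $\omega_{k+1}-\omega_k\asymp(\lambda/M)^{1/3}$ tend to infinity. In particular these $n_k$ are distinct. For $n\in\Z$ define
\[
L_nu=\int\chi(s)\,u(s,0)\,e^{-i(\lambda s-n\sigma(s))}\,ds,\qquad c_j(n)=L_n\phi_j .
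\]
The next lemma says that, on average, these coefficients are large at the $n_k$ and decay away from them.

\begin{lemma}\label{peaks}
For large $\lambda$,
\begin{align}
\sum_jw_j|c_j(n_k)|^2&\gtrsim\lambda^{2/3}M^{-2/3}&&(M<k\le2M),\label{on}\\
\sum_jw_j|c_j(n)|^2&\lesssim\frac{\lambda^{2/3}M^{-2/3}}{(1+d(n))^2}&&(\tfrac12\omega_M\le n\le3\omega_M).\label{off}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{on}, apply Lemma \ref{wave} with $\zeta=\zeta_k$ and $a=\chi e^{i(\omega_k-n_k)\sigma}$. By \eqref{normal}, $v$ satisfies the Neumann condition. By \eqref{trace}, $L_{n_k}v=\Ai(-\zeta_k)\int\chi^2\,ds$. Now (D2), (A2) and \eqref{size} give
\[
\sum_jw_j|c_j(n_k)|^2\gtrsim\frac{\zeta_k^{-1/2}}{\lambda^{-2/3}\zeta_k^{1/2}}\asymp\lambda^{2/3}M^{-2/3}.
\]

For \eqref{off}, put $\omega=n$ if $d(n)\ge1$, and $\omega=n+2$ otherwise. In both cases $d(\omega)\ge\frac12(1+d(n))$. Apply Lemma \ref{wave} with $\zeta=\lambda^{-1/3}\omega\asymp M^{2/3}$ and $a=\chi b^{-1}e^{i(\omega-n)\sigma}$. Then
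\[
v_y(s,0)=\lambda^{2/3}\Ai'(-\zeta)\,\chi\,e^{i(\lambda s-n\sigma)} .
\]
For a finite combination $u$ of eigenfunctions, Green's formula and \eqref{size} yield
\begin{align*}
\lambda^{2/3}|\Ai'(-\zeta)|\,|L_nu|
&=\bigl|\langle u,(\Delta+\lambda^2)v\rangle-\langle(\Delta+\lambda^2)u,v\rangle\bigr|\\
&\lesssim\lambda^{2/3}\zeta^{1/4}\|u\|_\lambda .
\end{align*}
By (A3), $|\Ai'(-\zeta)|\asymp\zeta^{3/4}\lambda^{-1/3}d(\omega)$. Hence
\[
|L_nu|\lesssim\lambda^{1/3}\zeta^{-1/2}d(\omega)^{-1}\|u\|_\lambda,
\]
and (D1) gives \eqref{off}.
\end{proof}

\section{Proof of Theorem \ref{general}}

\subsection{Proof of Proposition \ref{lower}}

We need the following count, which is proved in the appendix.

\begin{lemma}\label{count}
Uniformly in $r\in\R$ and integers $M\ge1$,
\[
\#\bigl\{(k,l):\ M<k,l\le2M,\ |\zeta_k+\zeta_l-r|\le M^{-181}\bigr\}\lesssim M^{2/7}.
\]
\end{lemma}

If $n_k+n_l=m$, then $|\zeta_k+\zeta_l-\lambda^{-1/3}m|\le\lambda^{-1/3}\le M^{-181}$, because $543=3\cdot181$. So every integer has $O(M^{2/7})$ representations as $n_k+n_l$ with $M<k,l\le2M$.

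We now work on $\R/2\pi\Z$ in the variable $\sigma$. Put
\[
G_j(\sigma)=\sum_{M<k\le2M}c_j(n_k)e^{-in_k\sigma},\qquad E_j=\sum_{M<k\le2M}|c_j(n_k)|^2 .
\]
Apply Parseval to $G_j^2$, and Cauchy--Schwarz to each of its Fourier coefficients. The bound on representations gives
\begin{equation}\label{L4}
\|G_j\|_{L^4}^4\lesssim M^{2/7}E_j^2 .
\end{equation}

Next let
\[
H_j=\chi f_j\,e^{-i\lambda s}\,\frac{ds}{d\sigma}=\frac1{2\pi}\sum_nc_j(n)e^{-in\sigma},
\]
so that $\|H_j\|_{L^1(d\sigma)}=\|\chi f_j\|_{L^1(ds)}$. Choose $\eta\in C_c^\infty((1/2,3))$ equal to $1$ on $[3/4,2]$, and put
\[
H_j^\flat=\frac1{2\pi}\sum_n\eta(n/\omega_M)\,c_j(n)\,e^{-in\sigma}.
\]
The kernel of this multiplier is uniformly bounded in $L^1$, so $\|H_j^\flat\|_{L^1}\lesssim\|\chi f_j\|_{L^1}$.

Since $\omega_{2M}/\omega_M\to2^{2/3}$, we have $\eta(n_k/\omega_M)=1$ for $M<k\le2M$ when $\lambda$ is large. H\"older's inequality and \eqref{L4} give
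\[
E_j=\int H_j^\flat\,\overline{G_j}\,d\sigma\le\|H_j^\flat\|_{L^{4/3}}\|G_j\|_{L^4}\lesssim\|H_j^\flat\|_{L^1}^{1/2}\|H_j^\flat\|_{L^2}^{1/2}M^{1/14}E_j^{1/2}.
\]
Thus $E_j\lesssim M^{1/7}\|\chi f_j\|_{L^1}\|H_j^\flat\|_{L^2}$. By Cauchy--Schwarz in $j$,
\begin{equation}\label{CS}
\Bigl(\sum_jw_jE_j\Bigr)^2\lesssim M^{2/7}\Bigl(\sum_jw_j\|\chi f_j\|_{L^1}^2\Bigr)\Bigl(\sum_jw_j\|H_j^\flat\|_{L^2}^2\Bigr).
\end{equation}

Summing \eqref{on} over $k$ gives
\[
\sum_jw_jE_j\gtrsim\lambda^{2/3}M^{1/3}.
\]
Only $O(M)$ of the $\omega_k$ lie below $4\omega_M$, so the sum of $(1+d(n))^{-2}$ over $\frac12\omega_M\le n\le3\omega_M$ is $O(M)$. Summing \eqref{off} over $n$ therefore gives
\[
\sum_jw_j\|H_j^\flat\|_{L^2}^2\lesssim\lambda^{2/3}M^{1/3}.
\]
Inserting both estimates in \eqref{CS}, we find
\[
\sum_jw_j\|\chi f_j\|_{L^1}^2\gtrsim\lambda^{2/3}M^{1/3-2/7}=\lambda^{2/3}M^{1/21}\asymp\lambda^{2/3+1/11403}.
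\]
This proves Proposition \ref{lower}.\qed

\subsection{Proof of Theorem \ref{boundary}}

Let $K$ be the maximum in the statement, with $K=0$ if the window contains no eigenvalue. Split the sum in Proposition \ref{lower} according to whether $|\lambda_j-\lambda|\le\lambda^{1/3}$. Proposition \ref{upper} bounds the first part and Lemma \ref{weyl} bounds the second. Hence
\[
\lambda^{2/3+\delta_0}\lesssim(K+1)(\log\lambda)^2+\lambda^{2/3}.
\]
For large $\lambda$ the last term can be absorbed on the left, and the theorem follows.\qed

\subsection{Topological arguments: Euler inequality}

Let $\widehat\Omega$ be the closed surface obtained by attaching a disc to each boundary circle of $\Omega$, and let $e(\widehat\Omega)$ be its Euler characteristic. The following variant of the inequality in \cite{JZ} needs no information about the nodal set near the rough part of the boundary.

\begin{lemma}\label{euler}
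$N(\phi_j)\ge\frac12K_\Gamma(\phi_j)+e(\widehat\Omega)-1$.
\end{lemma}

\begin{proof}
Let $x_0,\dots,x_K$ be successive points of $\Gamma$ at which the signs of $\phi_j$ alternate. We may assume $K\ge1$. The interior of a small half-disc about $x_i$ lies in a single nodal domain, to which we assign $x_i$. Suppose that $n$ nodal domains occur in this way.

In each of them, join the assigned points by an embedded tree that meets $\partial\Omega$ only at those points. These $n$ trees are disjoint, and consecutive points $x_i,x_{i+1}$ belong to different trees. Adding the $K$ boundary arcs $[x_i,x_{i+1}]$ gives a connected graph in $\widehat\Omega$ with Euler characteristic $n-K$.

One face of this graph contains the disc attached along $\Gamma$, and it borders the outer side of every arc. Consider a boundary walk of any other face. It must use an arc, since a walk confined to one tree would go all the way around that tree, and every tree is attached to an arc. It cannot use exactly one arc, since the rest of the walk would then join two consecutive points inside one tree.

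Each arc has only one inner side, so there are at most $1+K/2$ faces. Each face has Euler characteristic at most $1$. Therefore
\[
e(\widehat\Omega)\le(n-K)+1+K/2 .
\]
Since $N(\phi_j)\ge n$, the lemma follows.
\end{proof}

As $\delta<\delta_0$, Theorem \ref{general} follows from Theorem \ref{boundary} and Lemma \ref{euler}.\qed

\appendix

\section{Sums of two Airy zeros: Proof of Lemma \ref{count}}

We may assume that $M$ is large. Put $X=4M$ and $\epsilon=X^{-2}$. To a pair $(k,l)$ associate the point
\[
(x,y)=\Bigl(\frac{4k-3}X,\frac{4l-3}X\Bigr)\in[1,2]^2\cap X^{-1}\Z^2 .
\]

\subsection{Reduction to points near a curve}

Truncating the expansion in (A2), we obtain a fixed real polynomial $Q$, with $Q(0)=1$, such that
\[
\zeta_k=\Bigl(\frac{3\pi X}8\Bigr)^{2/3}S_\epsilon(x)+O(X^{-181}),\qquad S_\epsilon(x)=x^{2/3}Q(\epsilon x^{-2}).
\]
The pairs to be counted therefore satisfy
\[
|S_\epsilon(x)+S_\epsilon(y)-\gamma|\lesssim X^{-181},\qquad\gamma=(3\pi X/8)^{-2/3}r .
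\]
If there is any such pair, then $\gamma\in[1.9,3.3]$.

For small $\epsilon\ge0$, the function $S_\epsilon$ has derivative $\asymp1$ on $[0.1,4]$. Its range there contains $\gamma-S_\epsilon(x)$ for all $x\in[1,2]$. Thus
\[
Y(x)=S_\epsilon^{-1}\bigl(\gamma-S_\epsilon(x)\bigr)
\]
is smooth jointly in $(x,\gamma,\epsilon)$, including at $\epsilon=0$. Our points satisfy
\begin{equation}\label{near}
|y-Y(x)|\lesssim X^{-181}.
\end{equation}
In particular, distinct points have distinct abscissas.

Let $\mathcal P$ be the $36$-dimensional space of real polynomials of degree at most $5$ in each of $x$ and $y$. Cover $[1,2]$ by $O(X^{2/7})$ subintervals of length $\ell=c_1X^{-2/7}$, where $c_1$ is a small constant. We show that at most $60$ of our points lie over any one such interval $I'$.

\subsection{The points over $I'$ lie on an algebraic curve}

Take any $36$ of these points $(x_\mu,y_\mu)$, and form the determinant $D$ of the matrix $(x_\mu^iy_\mu^j)$, whose columns are indexed by $0\le i,j\le5$. Since $\sum(i+j)=180$, we have $D\in X^{-180}\Z$.

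By \eqref{near}, replacing each $y_\mu$ by $Y(x_\mu)$ changes $D$ by $O(X^{-181})$. The new matrix consists of $36$ functions with bounded derivatives, evaluated at $36$ points of $I'$. Taking divided differences of its rows shows that its determinant is
\[
O\Bigl(\prod_{\mu<\mu'}|x_\mu-x_{\mu'}|\Bigr)=O(\ell^{630}).
\]
Thus $|D|\lesssim c_1^{630}X^{-180}+X^{-181}$. For $c_1$ small and $X$ large, this forces $D=0$.

The matrix of monomials at all the points over $I'$ therefore has rank less than $36$. This also holds, trivially, if there are fewer than $36$ points. So some $P\in\mathcal P$ of norm $1$ vanishes at every one of them. By \eqref{near}, the function $p(x)=P(x,Y(x))$ satisfies
\begin{equation}\label{small}
|p(x)|\lesssim X^{-181}
\end{equation}
at each of their abscissas.

\subsection{The function $p$ is rarely small}

We claim that there is $c_2>0$ such that
\begin{equation}\label{order}
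\max_{0\le n\le60}|p^{(n)}(x)|\ge c_2
\end{equation}
for all $x\in[1,2]$, all $\gamma\in[1.9,3.3]$, all $P\in\mathcal P$ of norm $1$ and all small $\epsilon$. By compactness, it suffices to show that the left side is non-zero when $\epsilon=0$.

In that case the graph of $Y$ is an arc of the astroid
\[
(x,y)=\gamma^{3/2}(\cos^3\alpha,\sin^3\alpha),\qquad0<\alpha<\pi/2,
\]
on which $\alpha$ is a local coordinate equivalent to $x$. In this coordinate $p$ is a trigonometric polynomial of degree at most $30$. Unless it vanishes identically, its zeros have order at most $60$.

Suppose that it did vanish identically, and hence for all complex $\alpha$. For generic complex $x$, there are three choices of $\cos\alpha$ and two of $\sin\alpha$ for each. These give six distinct values of $y$. The polynomial $P(x,\cdot)$, of degree at most $5$, would have six roots. So $P=0$, a contradiction. This proves \eqref{order}.

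The derivatives of $p$ of order at most $61$ are uniformly bounded, and $\ell\to0$. By \eqref{order}, there is one $n\le60$ with $|p^{(n)}|\ge c_2/2$ throughout $I'$. If $61$ of our points lay over $I'$, we could take the $n$-th divided difference of $p$ at $n+1$ of their abscissas. These are $X^{-1}$-separated, so \eqref{small} would give
\[
|p^{(n)}(\xi)|\lesssim X^{n-181}\le X^{-121}
\]
at some $\xi\in I'$. This is impossible for large $X$.

Each of the $O(X^{2/7})$ intervals therefore carries at most $60$ points, which proves Lemma \ref{count}.\qed

\end{document}
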